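\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\p}{\partial}
\newcommand{\e}{\epsilon}
\newcommand{\mc}{\mathcal}
\newcommand{\ms}{\mathsf}
\newcommand{\lr}[1]{\langle #1\rangle}
\DeclareMathOperator{\dv}{div}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}
\title{Non-uniqueness for the Zakharov system in dimension $d\ge 4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Uniqueness is shown to fail for the Zakharov system in every dimension $d\ge4$, arbitrarily close to the endpoint $H^{(d-3)/2}\times H^{(d-4)/2}$ of the well-posedness theory. Every element of a dense set of initial data generates a continuum of solutions, each of them a strong limit of smooth solutions. For $d\ge6$ this happens in the energy space, and all the solutions conserve mass and energy.
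\end{abstract}
\maketitle

\section{Introduction}

Langmuir waves in a plasma are modelled by the Zakharov system \cite{Z,SS}. Its scalar form couples the envelope $u:\R^{1+d}\to\mathbb C$ of the electric field to the deviation $v:\R^{1+d}\to\R$ of the ion density through
\[
 i\p_tu+\Delta u=vu,\qquad \p_t^2v-\Delta v=\Delta|u|^2 .
\]
In terms of $V=v-i|\nabla|^{-1}\p_tv$, the equations read
\begin{equation}\label{eq:Z}
 i\p_tu+\Delta u=\Re(V)u,\qquad i\p_tV+|\nabla|V=-|\nabla||u|^2 .
\end{equation}
Smooth solutions preserve the mass $\|u\|_{L^2}^2$ and the energy
\[
 E_Z(u,V)=\int_{\R^d}\tfrac12|\nabla u|^2+\tfrac14|V|^2+\tfrac12\Re(V)|u|^2\,dx .
\]
We prescribe $(u,V)(0)\in H^s(\R^d)\times H^\ell(\R^d)$. The energy space is $H^1\times L^2$. It is critical for $d=4$ and supercritical for $d\ge5$.

The Cauchy problem has a long history \cite{OT,BC,GTV,BGHN,KT}. For $d\ge4$, Candy, Herr and Nakanishi \cite{CHN} found all $(s,\ell)$ for which it is locally well-posed with an analytic flow map. The least regular of these spaces is given by
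\begin{equation}\label{eq:end}
 (s,\ell)=\Big(\frac{d-3}2,\frac{d-4}2\Big).
\end{equation}
There, solutions in $C_t(H^s\times H^\ell)$ are unique under the condition $u\in L^2_tW^{s,2^*}_x$, where $2^*=\frac{2d}{d-2}$. In dimension four this theory led to global existence \cite{CHN2} and scattering \cite{CN} below the ground state. For recent work on blow-up see \cite{KS,Yin,Liu}.

The negative results outside the region of \cite{CHN} concern the dependence on the data. The flow map is not $C^2$ \cite{CHN}, and norm inflation occurs \cite{Ho,Gr}. This leaves open whether the data still determine the solution. One might hope that they do, at least for solutions of finite energy which obey the conservation laws, or for limits of smooth solutions. For $d\le3$, finite energy solutions are indeed unique without further conditions \cite{MN}; see \cite{Ki} for the periodic problem. As far as we know, no failure of uniqueness has been established for \eqref{eq:Z} in any dimension.

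We prove that \eqref{eq:end} is a threshold for uniqueness itself. If $s\ge0$ and $s+\ell>0$, both nonlinearities are continuous on $H^s\times H^\ell$ with values in $H^{-d}$. A \emph{solution} then means an element of $C([0,T],H^s\times H^\ell)$ satisfying \eqref{eq:Z} in the sense of distributions, or equivalently in Duhamel form.

\begin{theorem}\label{thm:1}
Let $d\ge4$ and
\[
 0\le s<\frac{d-3}2,\qquad -s<\ell<\frac{d-4}2 .
\]
There is a dense set of data in $H^s\times H^\ell$ for each of which \eqref{eq:Z} has a continuum of distinct solutions on some common interval $[0,T]$. Each of these solutions satisfies $u\in L^2([0,T],W^{s,2^*})$, conserves mass, and is the limit in $C([0,T],H^s\times H^\ell)$ of a sequence of smooth solutions.
\end{theorem}

For $d\ge6$ this range contains the energy space.

\begin{theorem}\label{thm:2}
Let $d\ge6$. There is a dense set of data in $H^1\times L^2$ for each of which \eqref{eq:Z} has a continuum of distinct solutions $(u,V)\in C([0,T],H^1\times L^2)$. They satisfy $\Re(V)|u|^2\in C([0,T],L^1)$, conserve mass and energy, and are strong limits in the energy space of smooth solutions.
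\end{theorem}

Thus no solution is singled out by the conservation laws, by smallness of the data, by the endpoint Strichartz norm, or by approximability with smooth solutions. The theorems concern the region where both exponents are below \eqref{eq:end}. In particular they miss the energy space in dimension five, where $s=1$ is exactly the endpoint value. That case remains open.

Let us describe the mechanism. A Schr\"odinger wave packet of mass $m$, width $h$ and speed $K\gg1$ moves much faster than sound. It therefore acts on the wave equation as an impulse, changing $\p_tv$ by about $mK^{-1}h^{-d-1}$ along its path. A second packet which crosses this wake after a delay $t\lesssim h$ acquires a phase of size $tmK^{-2}h^{-d}$. For $t\approx K^{-1}\approx h$ this is $mh^{3-d}$, the square of the $H^{(d-3)/2}$ norm of the first packet. Below that regularity the coupling can be large although the packet is small. A tiny sideways displacement of the first packet then causes a much larger deflection of the second. We arrange infinitely many packets in this way, with crossing times accumulating at $t=0$. A perturbation of the $N$-th packet is amplified along the chain to a size independent of $N$. As $N\to\infty$, it disappears from the data but not from the solution.

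Three points need care. First, each packet should influence only the next one. We achieve this by sending the packets along skew lines. Second, the wakes are too rough for the known stability estimates. We put incoming waves into the data which are absorbed by the undeflected packets, so that only the small changes of the wakes survive. Third, errors are amplified along with the signal. We therefore make them vanish to high order at $t=0$, and prove a stability estimate with polynomial loss.

The idea of producing non-uniqueness from an instability that accumulates at the initial time comes from fluid mechanics \cite{JS,ABC}. Closest in spirit is the work of Coiculescu and Palasek \cite{CP} on the Navier--Stokes equations, where lacunary data generate a chain of interactions starting from infinite frequency. Combining a high order approximation with a lossy stability estimate goes back at least to Grenier \cite{Gre}. We avoid the derivative loss in the energy estimates by the device of Ozawa and Tsutsumi \cite{OT}. Non-uniqueness of rough weak solutions of other dispersive equations has been obtained by different methods, see \cite{Ch,QZ}.

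\subsection{Outline of the paper}
Section \ref{sec:not} fixes the parameters, the geometry and the function spaces. The undeflected packets are constructed in Section \ref{sec:ref}, and the amplification is proved in Section \ref{sec:sig}. In Section \ref{sec:app} these are assembled into approximate solutions, whose stability is the subject of Section \ref{sec:stab}. Theorems \ref{thm:1} and \ref{thm:2} are deduced in Section \ref{sec:main}.

\section{Notation and Preliminaries}\label{sec:not}

\subsection{Smooth solutions}
We use the local formulation
\begin{equation}\label{eq:F}
 \p_tZ=\mc F(Z):=\big(i\Delta u-ivu,\ \dv q,\ \nabla(v+|u|^2)\big),\qquad Z=(u,v,q),
\end{equation}
where $q$ takes values in $\R^d$. If $Z$ solves \eqref{eq:F}, then $u$ and $V=v-i|\nabla|^{-1}\dv q$ solve \eqref{eq:Z}. Put
\[
 r=\lceil d/2\rceil-1,\qquad\text{so that}\qquad 1\le r\le d-3,\quad r<d/2\le r+1 .
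\]
The following result is known, see \cite{GTV} and \cite[Theorems 1.1 and 8.1]{CHN}.

\begin{proposition}\label{prop:lwp}
Let $Z(0)$ be a Schwartz function with $q(0)$ a gradient. Then \eqref{eq:F} has a unique local solution in $C_tH^\infty$. It can be continued as long as $\|u\|_{H^{r+2}}+\|(v,q)\|_{H^{r+1}}$ stays bounded, and it depends continuously on the data in this norm.
\end{proposition}

These solutions are smooth in time with values in the Schwartz class. Indeed, $u$ solves a linear Schr\"odinger equation with an $H^\infty$ potential, and $(v,q)$ then solves a linear wave system with a Schwartz source.

\subsection{Parameters}
Let
\[
 \gamma=d+5,\qquad \beta=\gamma+2d+2,\qquad M_0=5\beta(d+7).
\]
We choose, in this order: a large $A$ depending on $d$; a small $\e>0$ depending on $d,s,\ell,A$; a large integer $n$; a large $M\in4\mathbb N$; and a small $h_0>0$. For $j\ge0$ set
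\begin{gather*}
 \mu_j=h_j^\e,\qquad h_{j+1}=\mu_jh_j,\qquad \kappa_j=\mu_j^\beta,\qquad R_j=\kappa_j^{-2},\qquad \nu_j=\mu_j^A,\qquad \delta_j=R_j^2\nu_j,\\
 t_j=\nu_jh_j,\qquad K_j=t_j^{-1},\qquad \sigma_j=h_j^\gamma,\qquad T=t_1+h_1^{5/4}.
\end{gather*}
The letter $C$ denotes constants depending only on $d$, and not on the choice of $A$. An exponent $O(\e)$ is bounded by $\e$ times a constant depending on $d$ and $A$. Implicit constants in $\lesssim$ may depend on $A,\e,n,M$ and on the number of derivatives involved. They never depend on $h_0$, on $j$, or on the parameters $N,\theta$ introduced later.

For the finitely many $C$ which occur, our choices ensure
\begin{equation}\label{eq:par}
 \delta_jR_j^C\le R_j^{-6},\qquad j^C\le\mu_j^{-1/4},\qquad
 \mu_j^{1/4}\le\frac{\kappa_{j+1}}{\kappa_j},\frac{\nu_{j+1}}{\nu_j},\frac{\delta_{j+1}}{\delta_j}\le1 .
\end{equation}

\subsection{Geometry}
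The $j$-th packet, $j\ge1$, has the width
\[
 w_j(t)=\big(h_j^2+4h_j^{-2}(t-t_j)^2\big)^{1/2}.
\]
Let $W_j=h_{j-1}/\mu_{j-1}$, and define $t_j^*>t_j$ by $w_j(t_j^*)=W_j$. Then $t_j^*-t_j\approx h_{j-1}^2$. The numbers $D_j=2K_j(t_j^*-t_j)\approx W_j/\nu_j$ satisfy
\begin{equation}\label{eq:D}
 D_{j+2}\le\mu_j^{1/2}D_{j+1},\qquad h_j\le\nu_jD_{j+1}\lesssim\mu_j^{-5/4}h_j .
\end{equation}
Let $\omega_j$ be the unit vector in the direction $(1,j^{-1},j^{-2},0,\dots,0)$. By Vandermonde's formula,
\begin{equation}\label{eq:van}
 \vartheta_j:=|\omega_j\wedge\omega_{j+1}|\gtrsim j^{-2},\qquad |\omega_j\wedge\omega_{j+1}\wedge\omega_k|\gtrsim j^{-6}\quad(k\ge j+2).
\end{equation}
Since $d\ge4$, all $\omega_j$ are orthogonal to the last coordinate vector $\mathbf e_d$. The centre of the $j$-th packet is
\[
 X_j(t)=p_j+2K_j(t-t_j)\omega_j,\qquad p_j=\sum_{k>j}D_k\omega_k .
\]
Hence $X_{j+1}(t_{j+1}^*)=p_j=X_j(t_j)$: packet $j+1$ passes through $p_j$, and packet $j$ does so after the delay $\hat t_j=t_j-t_{j+1}^*\approx t_j$.

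To packet $j$ we attach the coordinates
\[
 \tau=\tau_j(t)=\tfrac12\arctan\big(2h_j^{-2}(t-t_j)\big),\qquad z=\frac{x-X_j(t)}{w_j(t)},\qquad d\tau=w_j^{-2}dt,
\]
the interval $J_j=\tau_j([0,T])\subset(-\frac\pi4,\frac\pi4)$, and the tube
\[
 \mc T_j=\{(t,x):0\le t\le T,\ |z|\le4R_j\}.
\]
Note that $\tau_j^*:=\tau_j(t_j^*)\in(\frac34,\frac\pi4)$. We also need the time windows
\[
 G_j=\{|t-t_j|\le\delta_jh_j^2\},\qquad G_{j+1}^*=\{|t-t_{j+1}^*|\le\delta_jh_j^2\}.
\]
The window $G^*_{j+1}$ precedes $G_j$. Using $|\dot w_j|\le2/h_j$, we find
\begin{equation}\label{eq:win}
\begin{aligned}
 &|\tau_j|\le\delta_j, && w_j=h_j(1+O(\delta_j)) &&\text{on }G_j,\\
 &|\tau_{j+1}-\tau^*_{j+1}|\le\delta_{j+1}, && w_{j+1}=W_{j+1}(1+O(\delta_j)) &&\text{on }G_{j+1}^* .
\end{aligned}
\end{equation}
The next lemma lists all the ways in which sound can connect two packets.

\begin{lemma}[Separation]\label{lem:sep}
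Let $(t,x)\in\mc T_j$ and $(t',x')\in\mc T_k$ satisfy $|x-x'|\le|t-t'|$.
\begin{enumerate}
\item[(i)] If $k=j$, then $|t-t'|\lesssim R_jt_jw_j(t)$, $w_j(t')\approx w_j(t)$ and $|\tau_j(t)-\tau_j(t')|\le\delta_j$.
\item[(ii)] If $k>j$, then $k=j+1$, $t\in G_j$ and $t'\in G_{j+1}^*$.
\end{enumerate}
In particular, the tubes are pairwise disjoint.
\end{lemma}
\begin{proof}
In case (i) we have $2K_j|t-t'|\le|t-t'|+4R_j(w_j(t)+w_j(t'))$. The claims follow because $|\dot w_j|\le2\nu_jK_j$ and $R_j\nu_j\ll\delta_j\ll1$.

In case (ii) put $\lambda=2K_j(t-t_j)$ and $\lambda'=2K_k(t'-t_k)$. Then $w_j(t)\le h_j+\nu_j|\lambda|$, similarly for $w_k(t')$, and $|t-t'|\le h_j+\nu_j(|\lambda|+|\lambda'|)$. Therefore
\begin{equation}\label{eq:sep}
 |p_j-p_k+\lambda\omega_j-\lambda'\omega_k|\lesssim R_j\big(h_j+\nu_j|\lambda|+\nu_j|\lambda'|\big).
\end{equation}
Suppose that $k\ge j+2$. Then $|p_j-p_k-D_{j+1}\omega_{j+1}|\le2D_{j+2}$. By \eqref{eq:D} and \eqref{eq:van}, the left side of \eqref{eq:sep} is $\gtrsim j^{-6}(D_{j+1}+|\lambda|+|\lambda'|)$. The right side is $\lesssim R_j\nu_j(D_{j+1}+|\lambda|+|\lambda'|)$, which contradicts \eqref{eq:par}.

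So $k=j+1$. With $\lambda''=\lambda'-D_{j+1}=2K_{j+1}(t'-t^*_{j+1})$, \eqref{eq:sep} gives
\[
 j^{-2}(|\lambda|+|\lambda''|)\lesssim R_j\big(\mu_j^{-5/4}h_j+\nu_j|\lambda|+\nu_j|\lambda''|\big).
\]
Hence $|\lambda|+|\lambda''|\le R_j^2h_j$, which implies (ii).
\end{proof}

The mass of packet $j$ is $m_j$. We take $m_1=h_1^{d-3}$, and determine $m_{j+1}$ by
\begin{equation}\label{eq:gain}
 \Gamma_j:=\frac{m_{j+1}\hat t_j}{K_jK_{j+1}W_{j+1}^d},\qquad
 d\,\pi^{1-d/2}\sin(2\tau_j^*)\,\frac{\Gamma_j}{\vartheta_j}=\mu_j^{-\gamma-1}.
\end{equation}
Since $W_{j+1}=\mu_j^{-2}h_{j+1}$ and $t_{j+1}\le\mu_jt_j$, it follows that
\begin{equation}\label{eq:mass}
 m_j=h_j^{d-3+O(\e)},\qquad m_jt_j^3\le\mu_j^{-\gamma-2d}h_j^d .
\end{equation}

\subsection{Function spaces and moving frames}
Let $H=-\Delta_z+|z|^2-d$ and $g=\pi^{-d/4}e^{-|z|^2/2}$, so that $Hg=0$ and $H(z_ig)=2z_ig$. We combine a Galilei transform with the lens transform \cite{Ni}:
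\[
 \mc U_jb=m_j^{1/2}w_j^{-d/2}e^{i\phi_j}b(\tau,z),\qquad
 \phi_j=K_j\omega_j\cdot x-K_j^2t+\frac{\dot w_j}{4w_j}|x-X_j|^2-\tau d .
\]
As $w_j^3\ddot w_j=4$, a computation gives
\begin{equation}\label{eq:lens}
 (i\p_t+\Delta)\mc U_jb=w_j^{-2}\mc U_j(i\p_\tau-H)b .
\end{equation}
For $0<\kappa\le1$ and functions of $z$, define
\[
 \|f\|_{k,\kappa}=\sum_{|\alpha|+|\alpha'|\le k}\kappa^{|\alpha|+|\alpha'|}\|z^\alpha\p^{\alpha'}f\|_{L^2},\qquad
 |f|_{k,\kappa,p}=\sum_{|\alpha|\le k}\kappa^{|\alpha|}\|\p^\alpha f\|_{L^p},\qquad \|f\|_Y=\|f\|_{M_0,1}.
\]
Uniformly in $\kappa$, the group $e^{-i\tau H}$ is bounded with respect to $\|\cdot\|_{k,\kappa}$, and
\[
 \|ff'\|_{k,\kappa}\lesssim|f|_{k,\kappa,\infty}\|f'\|_{k,\kappa},\qquad |ff'|_{k,\kappa,1}\lesssim\|f\|_{k,\kappa}\|f'\|_{k,\kappa}.
\]
The space $Y$ is an algebra, and $\|f\|_{k,1}\le\kappa^{-k}\|f\|_{k,\kappa}$. We write $\|f\|_{\mathbb A}=\|\widehat f\|_{L^1}$. This norm is invariant under dilations and controls $\|f\|_{L^\infty}$.

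Fix a smooth radial function $\chi$ which equals $1$ on $|z|\le1$ and $0$ on $|z|\ge2$. A potential $v(t,x)$ is seen by packet $j$ as $\mc V_jv$, and a density $\varrho(\tau,z)$ produces the source $\mc D_j\varrho$, where
\[
 \mc V_jv=w_j^2\chi\Big(\frac z{2R_j}\Big)v,\qquad \mc D_j\varrho=m_jw_j^{-d}\mc Q_j\varrho,\qquad
 \mc Q_j\varrho=\chi\Big(\frac z{R_j}\Big)\chi\Big(\frac{-i\nabla_z}{R_j}\Big)\varrho .
\]
Both are supported in $\mc T_j$. By the Leibniz rule and the frequency cut-off,
\begin{equation}\label{eq:Q}
 \kappa^{|\alpha|}\|\nabla^i\p^\alpha\mc Q_j\varrho\|_{\mathbb A}\lesssim R_j^{d+i}|\varrho|_{|\alpha|,\kappa,1}.
\end{equation}

\subsection{Duhamel operators for the wave equation}
With $S(t)=|\nabla|^{-1}\sin(t|\nabla|)$, the retarded and the advanced solution of $(\p_t^2-\Delta)v=\Delta\rho$ are
\[
 \mc W^+\rho(t)=\int_0^tS(t-t')\Delta\rho(t')\,dt',\qquad \mc W^-\rho(t)=\int_t^TS(t'-t)\Delta\rho(t')\,dt'.
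\]
Their velocities are $q=\int_0^t\cos((t-t')|\nabla|)\nabla\rho\,dt'$ and $q=-\int_t^T\cos((t-t')|\nabla|)\nabla\rho\,dt'$, respectively. In both cases $\p_tv=\dv q$ and $\p_tq=\nabla(v+\rho)$, and the speed of propagation is one. We have $\|S(t)f\|_{L^\infty}\lesssim t\|f\|_{\mathbb A}$ for $t\ge0$. Cutting off $f$ and using the Sobolev embedding, we obtain the local version
\begin{equation}\label{eq:loc}
 |S(t)f(x)|\lesssim t\sum_{i\le d}h^i\|\nabla^if\|_{L^\infty(B(x,2h))}\qquad(0\le t\le h).
\end{equation}
A packet outruns its own sound, and so it hardly interacts with itself.

\begin{lemma}\label{lem:self}
The function $\mc V_j\mc W^\pm\mc D_j\varrho(\tau)$ depends only on $\varrho(\tau')$ with $|\tau'-\tau|\le\delta_j$. For all $k$ and $0<\kappa\le1$,
\[
 |\mc V_j\mc W^\pm\mc D_j\varrho(\tau)|_{k,\kappa,\infty}\lesssim h_j^{1/2}\sup_{|\tau'-\tau|\le\delta_j}|\varrho(\tau')|_{k,\kappa,1}.
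\]
\end{lemma}
\begin{proof}
By Lemma \ref{lem:sep}(i), only times with $|t-t'|\lesssim R_jt_jw_j$ contribute. By \eqref{eq:Q} and \eqref{eq:mass}, the estimate holds with the constant
\[
 w_j^2\,(R_jt_jw_j)^2\,m_jw_j^{-d-2}R_j^{d+2}\le R_j^{d+4}m_jt_j^2h_j^{2-d}=h_j^{1+O(\e)}.\qedhere
\]
\end{proof}

\section{The reference packets}\label{sec:ref}

Each undeflected packet is accompanied by the \emph{advanced} wave of its density. Packet $j+1$ has to traverse the incoming wave of packet $j$. This interaction is strong, but it is so brief that it amounts to multiplication by a phase.

\begin{proposition}\label{prop:ref}
There are functions $a_j,e_j$ on $J_j\times\R^d$, Schwartz in $z$, with the following properties. With $v_0=0$ and $v_j=\mc W^-\mc D_j|a_j|^2$,
\begin{equation}\label{eq:a}
 (i\p_\tau-H-\mc V_jv_{j-1}-\mc V_jv_j)a_j=e_j ,
\end{equation}
and for every $k$:
\begin{enumerate}
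\item[(i)] The propagator $U_j(\tau,\tau')$ of $i\p_\tau-H-\mc V_jv_{j-1}$ satisfies $\|U_j(\tau,\tau')f\|_{k,\kappa_j}\lesssim\|f\|_{k,\kappa_j}$. It equals $e^{-i(\tau-\tau')H}$ for $\tau,\tau'\le\tau_j^*-\delta_j$.
\item[(ii)] $\|a_j\|_{k,\kappa_j}\lesssim1$ and $\|e_j\|_{k,\kappa_j}\lesssim h_j^{M/2}$ on $J_j$.
\item[(iii)] $\|a_j-g\|_{k,\kappa_j}\lesssim h_j^{1/2}$ for $\tau\le\tau_j^*-\delta_j$.
\item[(iv)] $\|a_j\|_{k,1}\lesssim1$ for $\tau\le\frac12$.
\end{enumerate}
\end{proposition}
\begin{proof}
Statement (i) is clear for $j=1$. We show that (i) implies (ii)--(iv) for the same index, and that (iv) for $j$ implies (i) for $j+1$. The constants in (iv) will not depend on those in (i), so that no constants accumulate.

\textbf{Step 1: iteration.} Let $\mc A[a]=(\mc V_j\mc W^-\mc D_j|a|^2)a$, and define
\[
 a^{(0)}=U_j(\tau,0)g,\qquad a^{(p+1)}=a^{(0)}-i\int_0^\tau U_j(\tau,\tau')\mc A[a^{(p)}]\,d\tau'.
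\]
By (i) and Lemma \ref{lem:self}, $\sup_\tau\|a^{(p+1)}-a^{(p)}\|_{k,\kappa_j}\lesssim h_j^{(p+1)/2}$ for $p\le M$. Set $a_j=a^{(M)}$ and $e_j=\mc A[a^{(M-1)}]-\mc A[a^{(M)}]$. This gives \eqref{eq:a}, (ii) and (iii).

By the first claim of Lemma \ref{lem:self}, the restriction of $a^{(p)}$ to $\tau\le\tau_j^*-(p+1)\delta_j$ does not change if $U_j$ is replaced by $e^{-i(\tau-\tau')H}$. For that propagator the same estimates hold with $\kappa=1$. This proves (iv).

\textbf{Step 2: the phase.} By Lemma \ref{lem:sep}, $\mc V_{j+1}v_j$ vanishes unless $t\in G_{j+1}^*$, and then only the source $\rho_j=\mc D_j|a_j|^2$ at times $t'\in G_j$ contributes. For these times (iv) gives
\[
 |\p^\alpha\rho_j(t',x)|\lesssim m_jh_j^{-d-|\alpha|}\lr{(x-X_j(t'))/h_j}^{-4}.
\]
Choose a unit vector $\omega\perp\omega_j$ with $\omega\cdot\omega_{j+1}=\vartheta_j$. Since $t'-t\le2t_j\le h_j$, we may apply \eqref{eq:loc} and integrate in $t'$ to get
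\[
 |\p^\alpha v_j(t,x)|\lesssim m_jt_j^2h_j^{-d-1-|\alpha|}\lr{\omega\cdot(x-p_j)/h_j}^{-2}\qquad\text{on }\mc T_{j+1}.
\]
Consider the real function
\[
 \Phi(\tau,z)=\int^\tau\mc V_{j+1}v_j\,d\tau'=\chi\Big(\frac z{2R_{j+1}}\Big)\int_0^tv_j\big(t'',X_{j+1}(t'')+w_{j+1}(t'')z\big)\,dt''.
\]
For $|z|\le4R_{j+1}$, the $\omega$-component of $X_{j+1}+w_{j+1}z$ increases at a rate of at least $\vartheta_jK_{j+1}$. Moreover $w_{j+1}/h_j\approx\mu_j^{-1}$ on $G_{j+1}^*$. Thus \eqref{eq:mass} and the choice of $\beta$ yield, for $|\alpha|\ge1$,
\[
 |\p_z^\alpha\Phi|\lesssim\vartheta_j^{-1}m_jt_j^3h_j^{-d}\mu_j^{-|\alpha|}\lesssim\kappa_{j+1}^{-|\alpha|}.
\]
In particular, multiplication by $e^{\pm i\Phi}$ is bounded with respect to $\|\cdot\|_{k,\kappa_{j+1}}$.

If $(i\p_\tau-H-\mc V_{j+1}v_j)f=0$, then $\tilde f=e^{i\Phi}f$ solves
\[
 i\p_\tau\tilde f=(H+B)\tilde f,\qquad B=2i\nabla\Phi\cdot\nabla+i\Delta\Phi+|\nabla\Phi|^2 .
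\]
The operator $H+B$ is symmetric. Commuting it with $z^\alpha\p^{\alpha'}$ gives $|\p_\tau\|\tilde f\|_{k,\kappa_{j+1}}|\lesssim\kappa_{j+1}^{-2}\|\tilde f\|_{k,\kappa_{j+1}}$. We use this on the interval $|\tau-\tau_{j+1}^*|\le\delta_{j+1}$, whose length is less than $\kappa_{j+1}^2$. Outside this interval the potential vanishes, by \eqref{eq:win}. Hence (i) holds for $j+1$.
\end{proof}

\section{Amplification of a deflection}\label{sec:sig}

Fix $N\ge2$ and $\theta\in[-1,1]$. We perturb packet $N$ at time zero and leave the data of the other packets unchanged. For $j=N,\dots,1$ we look for $f_j$, and write
\[
 b_j=a_j+f_j,\qquad \varrho_j=|b_j|^2-|a_j|^2,\qquad \eta_j=\mc W^+\mc D_j\varrho_j,\qquad \eta_{N+1}=0 .
\]
The equation for $f_j$ is
\begin{equation}\label{eq:f}
 (i\p_\tau-H-\mc V_jv_{j-1})f_j=(\mc V_jv_j)f_j+(\mc V_j\eta_j+\mc V_j\eta_{j+1})(a_j+f_j).
\end{equation}
At the left endpoint of $J_j$, which corresponds to $t=0$, we prescribe
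\begin{equation}\label{eq:seed}
 f_j=0\quad(j<N),\qquad f_N=\frac{\theta\sigma_N}{\sin2\tau_N^*}\,ie^{-2i\tau}z_d\,g .
\end{equation}
By \eqref{eq:a}, equation \eqref{eq:f} says that
\begin{equation}\label{eq:b}
 \big(i\p_\tau-H-\mc V_j(v_{j-1}+v_j+\eta_j+\eta_{j+1})\big)b_j=e_j .
\end{equation}

Part (ii) of the next proposition states that, at time $t_j^*$, packet $j$ has been displaced by about $\theta\sigma_j\mathbf e_d$ in its own frame. Note that $\sigma_j=\mu_j^{-\gamma}\sigma_{j+1}\gg\sigma_{j+1}$.

\begin{proposition}\label{prop:sig}
The problem \eqref{eq:f}, \eqref{eq:seed} has solutions $f_N,\dots,f_1$, Schwartz in $z$, such that:
\begin{enumerate}
\item[(i)] $\|f_j\|_{M,\kappa_j}\le R_j^5\sigma_j$ on $J_j$.
\item[(ii)] There is $\xi_j\in\R^d$ with $|\xi_j-\theta\mathbf e_d|\le\sum_{k=j}^N\mu_k^{1/3}$ and
\[
 \|\varrho_j(\tau_j^*)+\sigma_j\,\xi_j\cdot\nabla(g^2)\|_Y\le\mu_j^{1/2}\sigma_j .
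\]
\item[(iii)] $\|\varrho_j(\tau)-\varrho_j(\tau_j^*)\|_Y\lesssim R_j^{-6}\sigma_j$ for $|\tau-\tau_j^*|\le\delta_j$.
\end{enumerate}
\end{proposition}
\begin{proof}
We use downward induction on $j$, and abbreviate $\mu=\mu_j$, $R=R_j$, $W=W_{j+1}$ and $\mc M=\mc V_j\eta_{j+1}$.

\textbf{Step 1: size of the incoming signal.} Let $j<N$. By Lemma \ref{lem:sep}, $\mc M$ vanishes unless $t\in G_j$. For such $t$ we have on $\mc T_j$
\begin{equation}\label{eq:eta}
 \eta_{j+1}(t)=\int_{G_{j+1}^*}S(t-t')\Delta\mc D_{j+1}\varrho_{j+1}(t')\,dt'.
\end{equation}
Both windows have length $2R^2h_jt_j$, and $h_j/W=\mu$. By \eqref{eq:gain} and \eqref{eq:par},
\begin{equation}\label{eq:pre}
 |G_j|\,|G_{j+1}^*|\,t_j\,m_{j+1}W^{-d-2}\approx R^4\mu^2\Gamma_j\frac{t_j}{t_{j+1}}\lesssim R^4\mu^{-\gamma-1}.
\end{equation}
Consequently
\[
 \int|\mc M|_{M,\kappa_j,\infty}\,d\tau\lesssim R^4\mu^{-\gamma-1}\sum_{|\alpha|\le M}(\kappa_j\mu)^{|\alpha|}\sup_{G_{j+1}^*}\|\Delta\p^\alpha\mc Q_{j+1}\varrho_{j+1}\|_{\mathbb A}.
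\]
By (ii) and (iii) for $j+1$, we have $\|\varrho_{j+1}\|_Y\lesssim\sigma_{j+1}$ on $G^*_{j+1}$. This bounds the terms with $|\alpha|\le M_0-d-3$ by a multiple of $\sigma_{j+1}$. For the other terms we use \eqref{eq:Q} and (i) for $j+1$, which give the bound
\[
 (\kappa_j\mu/\kappa_{j+1})^{|\alpha|}R_{j+1}^{d+7}\sigma_{j+1}\le\mu^{3|\alpha|/4}R_{j+1}^{d+7}\sigma_{j+1}\le\sigma_{j+1},
\]
because $|\alpha|\ge4\beta(d+7)$. Hence
\begin{equation}\label{eq:M}
 \int|\mc M|_{M,\kappa_j,\infty}\,d\tau\lesssim R^4\mu^{-1}\sigma_j .
\end{equation}
This is trivially true for $j=N$.

\textbf{Step 2: proof of (i) and (iii).} Write \eqref{eq:f} in Duhamel form with the propagator $U_j$. By Lemma \ref{lem:self}, the terms involving $v_j$ and $\eta_j$ are Lipschitz in $f_j$ on the unit ball of $\sup_\tau\|\cdot\|_{M,\kappa_j}$, with constant $O(h_j^{1/2})$. Together with \eqref{eq:M}, the contraction principle yields a solution of norm $\lesssim R^4\mu^{-1}\sigma_j$, which proves (i). All potentials are smooth and compactly supported in $z$, so $f_j$ is Schwartz.

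The potentials in \eqref{eq:a} and \eqref{eq:b} are real. Therefore
\[
 \p_\tau\varrho_j=-2\dv\Im(\bar b_j\nabla f_j+\bar f_j\nabla a_j)+2\Im(\bar f_je_j).
\]
By (i), the right side is $O(R^C\sigma_j)$ in $Y$. Now (iii) follows from \eqref{eq:par}.

\textbf{Step 3: the phase imprinted on packet $j$.} Let $j<N$ and $\Psi(z)=\int\mc M\,d\tau$. For $|z|\le R$,
\[
 \Psi(z)=\int_{G_j}\eta_{j+1}\big(t,X_j(t)+w_j(t)z\big)\,dt .
\]
We insert \eqref{eq:eta} and make the following replacements in turn.
\begin{itemize}
\item Replace $S(t-t')$ by $\hat t_j$. Here we use $\|(S(t)-t)f\|_{L^\infty}\lesssim t^3\|\Delta f\|_{\mathbb A}$, $t_j/W\le\nu_j$, and $|t-t'-\hat t_j|\lesssim R^2h_jt_j$.
\item Replace $\mc Q_{j+1}$ by the identity, using $\|\mc Q_{j+1}\varrho-\varrho\|_{C^2}\lesssim R^{-6}\|\varrho\|_Y$.
\item Replace $\varrho_{j+1}$ by $\varrho^*:=\varrho_{j+1}(\tau_{j+1}^*)$, using (iii) for $j+1$.
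\item Replace $w_j$ by $h_j$ and $w_{j+1}$ by $W$, using \eqref{eq:win}.
\end{itemize}
Each replacement changes the integrand by $O(R^{-6}t_jm_{j+1}W^{-d-2}\sigma_{j+1})$. By \eqref{eq:pre}, it changes $\Psi$ by $O(\mu\sigma_j)$. We arrive at
\[
 \Psi(z)=\hat t_jm_{j+1}W^{-d-2}\int_{G_j}\int_{G_{j+1}^*}(\Delta\varrho^*)\Big(\mu z+\frac{X_j(t)-X_{j+1}(t')}W\Big)dt'\,dt+O(\mu\sigma_j).
\]
The variable $\zeta=(X_j(t)-X_{j+1}(t'))/W$ ranges over a parallelogram in the plane $E_j$ spanned by $\omega_j$ and $\omega_{j+1}$. The Jacobian is $4K_jK_{j+1}\vartheta_jW^{-2}$, and the parallelogram contains the disc $|\zeta|\le R$. As $\varrho^*$ decays, we conclude that
\[
 \Psi(z)=F(\mu z)+O(\mu\sigma_j)\quad(|z|\le R),\qquad
 F(z):=\frac{\Gamma_j}{4\vartheta_j}\int_{E_j}\Delta\varrho^*(z+\zeta)\,d\zeta .
\]
By \eqref{eq:gain}, $\|F\|_{C^2}\lesssim\mu^{-1}\sigma_j$. With $P=-\mu\nabla F(0)$, Taylor's formula gives
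\begin{equation}\label{eq:Psi}
 -i\Psi g=-iF(0)g+i(P\cdot z)g+\tilde e,\qquad \|\lr z^{M_0}\tilde e\|_{L^1}\lesssim\mu\sigma_j .
\end{equation}
The region $|z|>R$ is negligible here, by \eqref{eq:M} and the decay of $g$.

It remains to compute $P$. Let $\Pi_j$ be the orthogonal projection onto $E_j^\perp$. Then
\[
 \int_{E_j}g^2(z+\zeta)\,d\zeta=\pi^{1-d/2}e^{-|\Pi_jz|^2},\qquad \nabla^2\Delta e^{-|\Pi_jz|^2}\big|_{z=0}=4d\,\Pi_j .
\]
Inserting (ii) for $j+1$ into the definition of $F$, and using \eqref{eq:gain}, we obtain
\[
 \xi_j:=\sigma_j^{-1}\sin(2\tau_j^*)P=\Pi_j\xi_{j+1}+O(\mu^{1/2}).
\]
The projection $\Pi_j$ has norm one and fixes $\mathbf e_d$. Hence $\xi_j$ obeys the bound stated in (ii).

\textbf{Step 4: proof of (ii).} Let $\tau_-=\tau_j^*-\delta_j$. Up to this time, $U_j$ is the propagator of $H$ and $a_j=g+O(h_j^{1/2})$. Let $j<N$. In the Duhamel formula for $f_j(\tau_-)$, everything except the contribution of $\mc Mg$ is $O(h_j^{1/2}R^5\sigma_j)$ in $\|\cdot\|_{M,\kappa_j}$. Moreover $\mc M$ is supported in $|\tau'|\le\delta_j$, where $\|(e^{i\tau'H}-1)f\|_Y\lesssim\delta_jR^C\|f\|_{M,\kappa_j}$. Thus, by \eqref{eq:par} and \eqref{eq:Psi},
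\begin{equation}\label{eq:fm}
 f_j(\tau_-)=-iF(0)g+ie^{-2i\tau_-}(P\cdot z)g+e^{-i\tau_-H}\tilde e+O(\mu\sigma_j)\qquad\text{in }Y .
\end{equation}
For $j=N$, formula \eqref{eq:fm} follows from \eqref{eq:seed} with $F=0$, $\tilde e=0$, $\xi_N=\theta\mathbf e_d$ and $P=\sigma_N\xi_N/\sin2\tau_N^*$.

By (i) and Proposition \ref{prop:ref}(iii), $\varrho_j(\tau_-)=2g\,\Re f_j(\tau_-)+O(\mu\sigma_j)$ in $Y$. The first term of \eqref{eq:fm} is purely imaginary. The second contributes $-\sin(2\tau_-)P\cdot\nabla(g^2)$. For the third we use Mehler's formula. Since $\sin2\tau_-\approx1$, the kernel of $e^{-i\tau_-H}$ is a bounded constant times $e^{i\Omega(z,z')}$, where $\Omega$ is a real quadratic form with bounded coefficients. Hence
\[
 \|g\,e^{-i\tau_-H}\tilde e\|_Y\lesssim\|\lr z^{M_0}\tilde e\|_{L^1}\lesssim\mu\sigma_j .
\]
Altogether $\varrho_j(\tau_-)=-\sigma_j\xi_j\cdot\nabla(g^2)+O(\mu\sigma_j)$ in $Y$. Together with (iii), this proves (ii).
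\end{proof}

\section{Approximate solutions}\label{sec:app}

Let $q_j$ and $\tilde q_j$ be the velocities of $v_j$ and $\eta_j$, and put
\[
 u_j=\mc U_j\big(\chi(z/R_j)b_j\big),\qquad Z_j=(u_j,\ v_j+\eta_j,\ q_j+\tilde q_j),\qquad Z^\flat=\sum_{j=1}^NZ_j .
\]
Each $Z_j$ is supported in a ball which does not depend on $N$ or $\theta$.

\begin{lemma}\label{lem:size}
For $i\le r+3$ we have
\begin{align}
 |\nabla^iu_j|&\lesssim h_j^{(d-3)/2+O(\e)}K_j^iw_j^{-d/2},\label{eq:u}\\
 \|\nabla^i(v_j,q_j)\|_{L^\infty}&\lesssim h_j^{-2-i+O(\e)},\label{eq:v}\\
 \|\nabla^i(\eta_j,\tilde q_j)\|_{L^\infty}&\le h_j .\label{eq:small}
\end{align}
For $t\ge2t_j$, the bound \eqref{eq:small} also holds for $(v_j,q_j)$. If $0\le s'<\frac{d-3}2$ and $-\frac12\le\ell'<\frac{d-4}2$, then
\begin{equation}\label{eq:sob}
\begin{aligned}
 \|u_j\|_{L^\infty_tH^{s'}\cap L^2_tW^{s',2^*}}&\lesssim h_j^{\frac{d-3}2-s'+O(\e)},\\
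 \|(v_j,q_j,\eta_j,\tilde q_j)\|_{L^\infty_tH^{\ell'}}&\lesssim h_j^{\frac{d-4}2-\ell'+O(\e)}.
\end{aligned}
\end{equation}
\end{lemma}
\begin{proof}
On $\mc T_j$ we have $|\nabla\phi_j|\lesssim K_j$, $|\nabla^2\phi_j|\lesssim K_j^2$ and $\kappa_j^{-1}w_j^{-1}\le K_j$. So every derivative of $u_j$ costs at most a factor $K_j$. Since $\|b_j\|_{M,\kappa_j}\lesssim1$, this gives \eqref{eq:u}. It also gives the first line of \eqref{eq:sob}, by interpolation, because $\|w_j^{-d/2}b_j\|_{L^{2^*}_x}=w_j^{-1}\|b_j\|_{L^{2^*}_z}$ and $\int w_j^{-2}dt\le\frac\pi2$.

By \eqref{eq:Q},
\[
 \|\nabla^i(v_j,q_j)(t)\|_{L^\infty}\lesssim h_j^{d-3+O(\e)}\int_t^Tw_j^{-d-1-i}dt'.
\]
For $p>1$ we have $\int_\R w_j^{-p}dt\approx h_j^{2-p}$ and $\int_{2t_j}^\infty w_j^{-p}dt\approx h_j\nu_j^{1-p}$. This proves both claims on $(v_j,q_j)$. For $(\eta_j,\tilde q_j)$, the bound \eqref{eq:v} holds with the extra factor $\sigma_j$, and \eqref{eq:small} follows from the choice of $\gamma$.

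Finally, let $\rho$ be $\mc D_j|a_j|^2$ or $\mc D_j\varrho_j$. Then $\|\nabla\rho\|_{H^{\ell'}}$ is bounded by $h_j^{d-3+O(\e)}w_j^{-d/2-1}$ times $w_j^{-\ell'}$ if $\ell'\le0$, and times $h_j^{-\ell'}$ if $\ell'\ge0$. Integrating in time proves the second line of \eqref{eq:sob}.
\end{proof}

To obtain a dense set of data we add a background. Let $Z^\circ$ be the solution from Proposition \ref{prop:lwp} with data $(u^\circ,v^\circ,\nabla\phi^\circ)$, where $u^\circ,v^\circ,\phi^\circ\in C_0^\infty$. After a translation, we may assume that these functions are supported in a ball $B(-3L\mathbf e_d,L)$ with $L\ge1$. From now on, $h_0$ and the implicit constants may also depend on $Z^\circ$. We measure errors in the norm
\[
 \|\mc E\|_*=\|\lr x\mc E\|_{H^{r+2}}+\|\mc E\|_{W^{r+2,\infty}}.
\]

\begin{proposition}\label{prop:app}
There are smooth functions $Y_j$, supported in $\mc T_j\cap\{t\le2h_j^6,\ |x|\le3\}$, with $Y_j(0)=0$ and $\|Y_j\|_{W^{r+3,\infty}}\le h_j$, such that
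\[
 Z^a=Z^\circ+\sum_{j=1}^N(Z_j+Y_j)\qquad\text{satisfies}\qquad\|\p_tZ^a-\mc F(Z^a)\|_*\le t^n\quad\text{on }[0,T].
\]
\end{proposition}
\begin{proof}
\textbf{Step 1: the error of $Z^\flat$.} By Lemma \ref{lem:sep}, the $u_j$ have disjoint supports, and the second component of $Z^\flat$ equals $v_{j-1}+v_j+\eta_j+\eta_{j+1}$ on $\mc T_j$. Write $\chi_j=\chi(z/R_j)$. By \eqref{eq:lens} and \eqref{eq:b}, we have $\p_tZ^\flat-\mc F(Z^\flat)=\sum_j\mc E_j$ with
\[
 \mc E_j=\Big(-iw_j^{-2}\mc U_j\big(\chi_je_j+[\Delta_z,\chi_j]b_j\big),\ 0,\ m_jw_j^{-d}\nabla_x\big(\mc Q_j|b_j|^2-\chi_j^2|b_j|^2\big)\Big).
\]
Apart from $\chi_je_j$, these terms involve only the parts of $b_j$ and $|b_j|^2$ at positions or frequencies of size at least $R_j=\kappa_j^{-2}$. Since $\|b_j\|_{M,\kappa_j}\lesssim1$ and $\|e_j\|_{M,\kappa_j}\lesssim h_j^{M/2}$, both inner brackets are $O(\kappa_j^{M/2-C})$ in $\|\cdot\|_{M/2,\kappa_j}$. With $h=h_j$ and $[f]_k=\sum_{|\alpha|\le k}h^{2|\alpha|}\|\p_x^\alpha f\|_{L^\infty}$, we deduce
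\[
 [\mc E_j]_{M/4}\lesssim\ms e:=h^{-C}\kappa_j^{M/2}.
\]

\textbf{Step 2: correction near $t=0$.} For $0\le t\le2h^6$ define
\[
 Y^{(0)}=0,\qquad Y^{(p+1)}(t)=\int_0^t\big(\mc F(Z^\flat+Y^{(p)})-\mc F(Z^\flat)-\mc E_j\big)\,dt'.
\]
The operator $\mc F$ is local, $\mc E_j$ is supported in $|z|\le2R_j$, and $X_j,w_j$ change by much less than $h$ on this time interval. So all $Y^{(p)}$ are supported in $\mc T_j\cap\{|x|\le3\}$. On this set, the first two components of $Z^\flat$ are $u_j$ and $v_j+\eta_j$. By the proof of Lemma \ref{lem:size}, they are $O(h^{-3})$ in $[\cdot]_{M/4}$. Thus $Y\mapsto\mc F(Z^\flat+Y)$ is Lipschitz on the unit ball from $[\cdot]_k$ to $[\cdot]_{k-2}$, with constant $O(h^{-5})$. By induction,
\[
 [\p_t(Y^{(p+1)}-Y^{(p)})]_{M/4-2p}\lesssim(th^{-5})^p\,\ms e\qquad(p\le n).
\]
Let $Y_j=\chi(t/h^6)Y^{(n)}$. Adding $Y_j$ replaces $\mc E_j$ by $\p_t(Y^{(n)}-Y^{(n+1)})$ for $t\le h^6$, and by a term of size $O(\ms e)$ for $t\ge h^6$. In both cases the new error is $O((t/h^6)^n\ms e)$ in $[\cdot]_{M/4-2n}$, and it is supported in $|x|\le h^{-2}$. If $M$ is large in terms of $n$ and $\e$, its norm $\|\cdot\|_*$ is at most $h_jt^n$, and $Y_j$ obeys the stated bound. Corrections with different indices do not interact, as the tubes are disjoint.

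\textbf{Step 3: the background.} All $Z_j$ and $Y_j$ are supported in $\mc C=\{|x_d|\le\frac14(1+|x|)\}$, which is disjoint from $B(-3L\mathbf e_d,L)$. As $\mc F$ is local, all derivatives of $Z^\circ$ vanish on $\{0\}\times\mc C$. Taylor's formula gives
\[
 |\p^\alpha Z^\circ|\lesssim t^{2k}\lr x^{-2k}\quad\text{on }[0,T]\times\mc C,\quad\text{for every }k.
\]
On $\mc T_j$ we have $t\lesssim t_j\lr x$, and the same is true on the support of the advanced wave $v_j$. There the bound improves to $t_j^kt^k\lr x^{-k}$. By Lemma \ref{lem:size}, the cross terms between $Z^\circ$ and $Z_j+Y_j$ are therefore $O(h_jt^{n+1})$ in $\|\cdot\|_*$. Summation over $j$ completes the proof.
\end{proof}

\section{Stability}\label{sec:stab}

Write $Z^a=(u^a,v^a,q^a)$ and $\mc E=(\mc E^u,\mc E^v,\mc E^q)=\p_tZ^a-\mc F(Z^a)$. We divide $[0,T]$ into the intervals
\[
 I_j=[t_j-h_j^{5/4},t_j+h_j^{5/4}],\qquad 1\le j\le N,
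\]
and the intervals $I_j'$ between $I_{j+1}$ and $I_j$, where $I_N'$ starts at $0$. The coefficients of the linearized equation are large. However, the product of the couplings from $v$ to $u$ and back is small on each of these intervals.

\begin{lemma}\label{lem:coef}
Let $I$ be $I_j$ or $I_j'$, and put $h=h_j$, $\Lambda=h^{-21/20}$ and
\[
 \ms u=\int_I\Big(\sum_{i\le2}\Lambda^{-i}\|\nabla^iu^a\|_{L^\infty}+\Lambda^{-2}\|\p_tu^a\|_{L^\infty}\Big)dt .
\]
Then, on $I\times\R^d$,
\begin{gather}
 \|v^a\|_{L^\infty_{t,x}}+\|\p_tv^a\|_{L^1_tL^\infty_x}\le\Lambda^2,\label{eq:c1}\\
 \ms u^2(1+\Lambda^2|I|)+\ms u\,|I|\,\|u^a\|_{L^\infty_{t,x}}\le h^{1/10},\label{eq:c2}\\
 \|(u^a,v^a,q^a)\|_{W^{r+1,\infty}}+\|\lr xu^a\|_{W^{1,\infty}}+\|\lr x^{-3/4}\nabla^{r+2}u^a\|_{L^\infty}\le h^{-C}.\label{eq:c3}
\end{gather}
\end{lemma}
\begin{proof}
The contributions of $Z^\circ$ and of the $Y_k$ are $O(1)$. If $k\ge j+2$, then $t\ge t_{j+1}\ge2t_k$ on $I$. Lemma \ref{lem:size} therefore gives $\|\nabla^i(v^a,q^a)\|_{L^\infty}\le h^{-2-i+O(\e)}$ for $i\le r+1$. As $|I|\le h$ and $\p_tv^a=\dv q^a+\mc E^v$, this proves \eqref{eq:c1} and the wave part of \eqref{eq:c3}. The equation for $u^a$ then shows that $\p_tu^a$ may be ignored when estimating $\ms u$. We apply \eqref{eq:u} to three groups of packets.

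If $k<j$, then $t\le t_k/2$ and $w_k\ge\nu_k$. Hence $\|u_k\|_{L^\infty}\le h_k^{1/2+O(\e)}$, and also $K_k\le\Lambda$. These packets contribute $O(1)$ to the integrand of $\ms u$.

If $k\ge j+2$, then $|\nabla^iu_k|\lesssim h_k^{d-3/2-i+O(\e)}t^{-d/2}$ with $t\ge h^{1+O(\e)}$. For $i\le2$, the sum of $\Lambda^{-i}\|\nabla^iu_k\|_{L^\infty}$ over these $k$ is at most $h^{(d-3)/2+O(\e)}\le1$. Moreover $h^CK_k\le\lr x\lesssim K_k$ on the support of $u_k$. Hence $\sum_k\|\lr x^\lambda\nabla^iu_k\|_{L^\infty}\le h^{-C}$ whenever $|\lambda|\le1$ and $i+\lambda\le d-\frac74$. Since $1\le r\le d-3$, this covers all terms of \eqref{eq:c3}. For the packets with $k\le j+1$, the bound \eqref{eq:c3} is immediate.

If $k\in\{j,j+1\}$, then $K_k\le\Lambda$ and
\[
 \|u_k(t)\|_{L^\infty}\lesssim h^{-3/2+O(\e)}\lr{(t-t_k)/h_k^2}^{-d/2}.
\]
The integral of the right side over $\R$ is $h^{1/2+O(\e)}$. Outside $I_k$, its supremum is at most $h^{O(\e)}$ and its integral at most $h^{5/4+O(\e)}$, because $d\ge4$. We conclude that
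\[
\begin{array}{llll}
 \ms u\le h^{1/2+O(\e)},&\|u^a\|_{L^\infty}\le h^{-3/2+O(\e)},&|I|=2h^{5/4}&\text{if }I=I_j,\\[2pt]
 \ms u\lesssim h,&\|u^a\|_{L^\infty}\le h^{O(\e)},&|I|\le h&\text{if }I=I_j'.
\end{array}
\]
In both cases \eqref{eq:c2} follows.
\end{proof}

\begin{proposition}\label{prop:stab}
The smooth solution $Z$ of \eqref{eq:F} with $Z(0)=Z^a(0)$ exists on $[0,T]$. The difference $(\varphi,\psi,\zeta)=Z-Z^a$ satisfies
\[
 \mc X(t):=\|\varphi\|_{H^{r+2}}+\|(\psi,\zeta)\|_{H^{r+1}}+\|\lr x\varphi\|_{L^2}+\|\lr x^{3/4}(\psi,\zeta)\|_{L^2}\le h_0^n .
\]
\end{proposition}
\begin{proof}
Proposition \ref{prop:lwp} applies, since $Z^a(0)\in C_0^\infty$ and $q^a(0)$ is a gradient. Let $v=v^a+\psi$. Following \cite{OT}, we use as an additional unknown the function
\[
 y=\Delta\varphi-v\varphi-\psi u^a,
\]
which is essentially $-i\p_t\varphi$. The equations are
\begin{align*}
 \p_t\varphi&=i(\Delta-v)\varphi-i\psi u^a-\mc E^u,\\
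 \p_ty&=i(\Delta-v)y-\varphi\,\p_tv^a-(u^a+\varphi)\p_t\psi-\psi\,\p_tu^a-(\Delta-v)\mc E^u,\\
 \p_t\psi&=\dv\zeta-\mc E^v,\\
 \p_t\zeta&=\nabla\psi+\nabla\big(2\Re(\bar u^a\varphi)+|\varphi|^2\big)-\mc E^q .
\end{align*}
Fix $I$ and $h$ as in Lemma \ref{lem:coef}, and let $t_-=\min I$. We work on a subinterval $[t_-,t_+]$ on which $Z$ exists and $\mc X\le1$. Suprema refer to this subinterval, and $\|\cdot\|$ is the $L^2$ norm. Put
\[
 \mc B=h^{-C}\big(\mc X(t_-)+h^n+\sup\mc X^2\big),
\]
where $C$ will be increased finitely many times.

Since $r<d/2\le r+1$, the space $H^{r+2}$ is an algebra which acts on $H^r$ by multiplication. For the same reason,
\[
 \|[\p^\alpha,\psi]y\|\lesssim\|\psi\|_{H^{r+1}}\|y\|_{H^r}\qquad(|\alpha|\le r).
\]
Also $\|y\|_{H^r}\le h^{-C}\mc X$, and the real potential $v$ drops out of $L^2$ estimates. Consequently, in the energy estimates below, the initial values, the terms containing $\mc E$ and the quadratic terms are all bounded by $\mc B$.

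\textbf{Step 1: lowest order.} Let
\[
 \ms a=\sup(\|y\|+\Lambda^2\|\varphi\|),\qquad \ms b=\sup\|\nabla(\psi,\zeta)\|,\qquad \ms c=\sup\|\psi\| .
\]
The first equation gives $\Lambda^2\sup\|\varphi\|\lesssim\mc B+\Lambda^2\ms u\ms c$. The second, together with \eqref{eq:c1}, then gives
\[
 \ms a\lesssim\mc B+\ms u(\ms b+\Lambda^2\ms c).
\]
By the definition of $y$, we have $\|\Delta\varphi\|\lesssim\mc B+\ms a+\|u^a\|_{L^\infty}\ms c$. The last two equations therefore yield
\[
 \ms b\lesssim\mc B+\ms u\big(\ms a+\|u^a\|_{L^\infty}\ms c\big),\qquad \ms c\lesssim\mc B+|I|\,\ms b .
\]
Combining these bounds and using \eqref{eq:c2}, we find $\ms b\lesssim\mc B+h^{1/10}\ms b$. Thus $\ms a$, $\ms b$, $\ms c$ and $\sup\|\varphi\|_{H^2}$ are $\lesssim\mc B$.

\textbf{Step 2: weights.} By \eqref{eq:c3},
\begin{align*}
 \p_t\|\lr x\varphi\|&\lesssim\|\varphi\|_{H^1}+h^{-C}\|\psi\|+\|\mc E\|_*,\\
 \p_t\|\lr x^{3/4}(\psi,\zeta)\|&\lesssim\|\lr x^{3/4}(\psi,\zeta)\|+h^{-C}\|\varphi\|_{H^1}+\|\lr x\varphi\|^{3/4}\|\varphi\|_{L^\infty}^{1/4}\|\nabla\varphi\|_{L^8}+\|\mc E\|_* .
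\end{align*}
As $H^{r+1}\subset L^8$, Step 1 and Gronwall's inequality show that both weighted norms are $\lesssim\mc B$.

\textbf{Step 3: higher order.} Let $1\le k\le r$, and suppose that
\[
 \sup\big(\|y\|_{H^{k-1}}+\|\varphi\|_{H^{k+1}}+\|(\psi,\zeta)\|_{H^k}\big)\lesssim\mc B .
\]
Put $\ms a_k=\sup\|\nabla^ky\|$ and $\ms b_k=\sup\|\nabla^{k+1}(\psi,\zeta)\|$. The definition of $y$ gives $\|\nabla^{k+2}\varphi\|\lesssim\mc B+\ms a_k$. Differentiate the equation for $y$ $k$ times, and the equations for $(\psi,\zeta)$ $k+1$ times. The only linear source terms of top order are $u^a\nabla^k\dv\zeta$ and $\bar u^a\nabla^{k+2}\varphi$. All other linear source terms are $\lesssim\mc B$, by \eqref{eq:c3} and the equations for $u^a$ and $v^a$. For $k=r$, the two terms $\psi\nabla^r\p_tu^a$ and $\varphi\nabla^{r+2}\bar u^a$ require in addition the weights from Step 2. Hence
\[
 \ms a_k\lesssim\mc B+\ms u\ms b_k,\qquad \ms b_k\lesssim\mc B+\ms u\ms a_k .
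\]
By \eqref{eq:c2}, $\ms a_k+\ms b_k\lesssim\mc B$, which advances the induction.

\textbf{Step 4: iteration.} We have shown that
\[
 \sup\mc X\le h^{-C_1}\big(\mc X(t_-)+h^n+\sup\mc X^2\big),
\]
with $C_1$ depending only on $d$. Choose $n\ge10C_1$ so large that $(1+\e)(n-3C_1)\ge n$. Suppose that $\mc X\le h_j^n$ at the left endpoint of $I_j'$. This is true for $j=N$, since $\mc X(0)=0$. We apply a continuity argument and Proposition \ref{prop:lwp}, first on $I_j'$ and then on $I_j$. This shows that $Z$ exists on $I_j'\cup I_j$ and that there
\[
 \mc X\le h_j^{n-3C_1}\le h_{j-1}^n .
\]
Downward induction on $j$ completes the proof.
\end{proof}

\section{Proofs of the main results}\label{sec:main}

\subsection{Proof of Theorem \ref{thm:1}}
Fix $s'\in(s,\frac{d-3}2)$ and $\ell'\in(\ell,\frac{d-4}2)$ with $\ell'\ge-\frac12$. Choose $\e$ so small that the exponents in \eqref{eq:sob} are at least some $c_0>0$. Let $Z^{N,\theta}=(u^{N,\theta},v^{N,\theta},q^{N,\theta})$ be the smooth solution given by Proposition \ref{prop:stab}, and let $\mc H=H^s\times H^\ell\times H^\ell$.

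\textbf{The data.} We have $Y_j(0)=0$, $\eta_j(0)=0$ and $\tilde q_j(0)=0$, and $f_j$ vanishes at $t=0$ for $j<N$. So by \eqref{eq:sob}, $Z^{N,\theta}(0)$ converges in $\mc H$ as $N\to\infty$, uniformly in $\theta$, to
\[
 Z_0=Z^\circ(0)+\sum_{j\ge1}\big(\mc U_j(\chi(z/R_j)a_j),\,v_j,\,q_j\big)\big|_{t=0}.
\]
The limit does not depend on $\theta$, and $\|Z_0-Z^\circ(0)\|_{\mc H}\lesssim h_1^{c_0}$. Up to translation, the admissible backgrounds are arbitrary pairs $(u^\circ,v^\circ+i|\nabla|\phi^\circ)$ with $u^\circ,v^\circ,\phi^\circ\in C_0^\infty$. These are dense in $H^s\times H^\ell$. Since $h_0$ may be taken arbitrarily small, the data obtained from $Z_0$ and its translates are dense as well.

\textbf{Compactness.} By \eqref{eq:sob} and Propositions \ref{prop:app} and \ref{prop:stab}, the family $Z^{N,\theta}$ is bounded in $L^\infty_t(H^{s'}\times H^{\ell'}\times H^{\ell'})$, and $u^{N,\theta}$ is bounded in $L^2_tW^{s,2^*}$. Each $Z_j+Y_j$ is supported in a fixed ball, the sum over $j>j_0$ is uniformly small in $\mc H$ for large $j_0$, and $Z^{N,\theta}-Z^a$ is bounded in a weighted space. Hence all values $Z^{N,\theta}(t)$ lie in one compact subset of $\mc H$. By the equation, $\p_tZ^{N,\theta}$ is bounded in $L^\infty_tH^{-d}$. By the Arzel\`a--Ascoli theorem, the family is precompact in $C([0,T],\mc H)$.

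Every limit point as $N\to\infty$ solves \eqref{eq:F} with data $Z_0$, conserves mass, and satisfies $u\in L^2_tW^{s,2^*}$.

\textbf{Distinct limits.} Consider the functional
\[
 \mc O(u)=\int_{\R^d}x_d\,\chi\Big(\frac{x-X_1(t_1^*)}{2R_1W_1}\Big)|u(t_1^*,x)|^2\,dx,
\]
which is continuous on $C([0,T],L^2)$. The integral extends over a section of $\mc T_1$. There $u^{N,\theta}=u_1+O(h_0^n)$ in $L^2$, by Proposition \ref{prop:stab} and the bound on $Z^\circ$ in the proof of Proposition \ref{prop:app}. As $X_1\cdot\mathbf e_d=0$, we obtain
\[
 \mc O(u^{N,\theta})=\mc O_0+m_1W_1\int z_d\,\chi(z/R_1)^2\varrho_1(\tau_1^*,z)\,dz+O(h_0^n).
\]
Here $\mc O_0$ is the contribution of $|a_1|^2$, which is independent of $N$ and $\theta$. We use Proposition \ref{prop:sig}(ii) and the identity $-\int z_d\,\xi\cdot\nabla(g^2)\,dz=\xi\cdot\mathbf e_d$. For $n$ large, $h_0^n\le\mu_1m_1W_1\sigma_1$, and so
\[
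 \frac{\mc O(u^{N,\theta})-\mc O_0}{m_1W_1\sigma_1}=\theta+O(\mu_1^{1/3})
\]
uniformly in $N$ and $\theta$.

For fixed $N$, the data are affine in $\theta$ by \eqref{eq:seed}. Hence the left side is continuous in $\theta$. Given $c\in[-\frac12,\frac12]$, there is therefore $\theta_N\in[-1,1]$ for which it equals $c$. A subsequence of $Z^{N,\theta_N}$ converges to a solution $(u^c,v^c,q^c)$ with data $Z_0$ and
\[
 \mc O(u^c)=\mc O_0+c\,m_1W_1\sigma_1 .
\]
These solutions have distinct first components. Setting $V^c=v^c-i|\nabla|^{-1}\dv q^c$ completes the proof. \qed

\subsection{Proof of Theorem \ref{thm:2}}
For $d\ge6$ we have $\frac{d-3}2>1$, $\frac{d-4}2>0$ and $(d-3)+\frac{d-4}2>\frac d2$. We can therefore apply Theorem \ref{thm:1} with $s\ge1$, $\ell\ge0$ and $2s+\ell=\frac d2$. The resulting data are dense in $H^s\times H^\ell$, and hence in $H^1\times L^2$. By the H\"older and Sobolev inequalities, $(u,V)\mapsto\Re(V)|u|^2$ is continuous from $H^s\times H^\ell$ to $L^1$. In particular $E_Z$ is continuous on $H^s\times H^\ell$. The smooth approximations conserve energy and converge in $C([0,T],H^s\times H^\ell)$, so their limits conserve energy too. \qed

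\end{document}
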